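\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fb}{\mathfrak{b}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A Neumann--Dirichlet inequality with growing shift]{A Neumann--Dirichlet eigenvalue inequality with a universal growing index shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rohleder recently proved that the Neumann and Dirichlet Laplacian eigenvalues of a bounded, simply connected planar Lipschitz domain satisfy $\mu_{k+2}<\lambda_k$. We show that the shift $2$ can be replaced by one that grows like a power of $k$ and does not depend on the domain. We obtain such a shift also for arbitrary bounded Lipschitz domains in each dimension $d\geq4$. For $d\geq200$ we prove the conjectured inequality $\mu_{k+d}\le\lambda_k$ for all $k$, in strict form and with a shift exponentially large in $d$.
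\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded Lipschitz domain. We write
\[
 0=\mu_1<\mu_2\leq\mu_3\leq\dots\qquad\text{and}\qquad 0<\lambda_1<\lambda_2\leq\lambda_3\leq\dots
\]
for the eigenvalues of its Neumann and Dirichlet Laplacians, repeated according to multiplicity. Our main result is the following.

\begin{theorem}\label{thm:main}
For each $\alpha\in(0,\frac1{24})$ there is $c>0$, depending only on $\alpha$, such that
\begin{align}\label{eq:main}
 \mu_{k+2+\lfloor ck^\alpha\rfloor}<\lambda_k
\end{align}
for every bounded, simply connected Lipschitz domain $\Omega\subset\R^2$ and every $k\in\N$.
\end{theorem}

For this class of domains Rohleder proved $\mu_{k+2}\leq\lambda_k$ in \cite{R25} and $\mu_{k+2}<\lambda_k$ in \cite{R26}, extending Payne's theorem for smooth convex domains \cite{P55}. By Theorem~\ref{thm:main}, for every $N$ one has $\mu_{k+N}<\lambda_k$ from an index $k_0(N)$ on, and this index is the same for all domains in the class. The constant $c$ is small and we do not compute it. For the finitely many $k$ with $ck^\alpha<1$, \eqref{eq:main} is the theorem of \cite{R26}, which we quote. The disk shows that the shift cannot exceed $2$ at $k=1$ and that no exponent above $\frac12$ is possible. We do not expect $\frac1{24}$ to be optimal.

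In higher dimensions the method needs no topological assumption.

\begin{theorem}\label{thm:higher}
Let $\Omega\subset\R^d$ be any bounded Lipschitz domain and let $k\in\N$.
\begin{enumerate}
 \item[(i)] If $d\geq4$ and $0<\alpha<\frac{(d-1)(d-3)}{d(d+1)}$, then $\mu_{k+\lceil ck^\alpha\rceil}<\lambda_k$, where $c>0$ depends only on $d$ and $\alpha$.
 \item[(ii)] If $d\geq200$, then $\mu_{k+N}<\lambda_k$ with $N=\lceil10^{-10}d^{-5}(e/2)^d\rceil$. In particular, $\mu_{k+d}<\lambda_k$.
\end{enumerate}
\end{theorem}

Levine and Weinberger \cite{LW86} proved $\mu_{k+d}\leq\lambda_k$ for convex domains, and this is conjectured for all domains \cite[Conjecture 3.2.42]{LMP}. The best bound known for all domains and all $k$ was $\mu_{k+1}<\lambda_k$, due to Friedlander and Filonov \cite{F91,F04}. At $k=1$ one also has $\mu_3<\lambda_1$ \cite{TZ26,F26b}. Theorem~\ref{thm:higher} settles the conjecture for all but finitely many pairs $(d,k)$ with $d\geq4$. Filonov \cite{F26a} obtained a shift of order $(e/2)^d$ when $k=1$ or $\Omega$ is convex. He conjectured an exponentially large shift in general \cite[Conjecture 1.5]{F26a}, and part (ii) confirms this.

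Growing shifts were studied by Freitas and Gama \cite{FG}. They obtain the order $k^{1-1/d}$ for domains with two-term Weyl asymptotics and, from a result of Filonov and Safarov \cite{FS10}, the order $k^{1-3/d}$ for Lipschitz domains with $d\geq4$. These exponents are larger than ours, but they come from asymptotic statements whose constants or thresholds depend on the domain. The strict P\'olya inequalities for simply connected planar domains \cite{TW26} are uniform, but by themselves they give the shift $1$. To our knowledge, no unbounded shift was known to hold uniformly in any of the classes considered here.

Our starting point is Filonov's use of plane waves as test functions \cite{F04}, developed further in \cite{FS10,S13,F26a}. We add to each plane wave a small multiple of the single layer potential of its normal derivative, which produces a quadratic form with a large negative trace. In the plane we must also exclude that a few eigenvalues carry this trace. For that we multiply a test function by vortices and apply the Borsuk--Ulam theorem.

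\section{Preliminaries}

This section reduces both theorems to counting negative directions of a quadratic form and introduces the test functions. Throughout, $d=2$ or $d\geq4$. We fix $k$ and rescale $\Omega$ so that $\lambda_k=1$. Let
\[
 n:=\#\{j:\mu_j<1\}-\#\{j:\lambda_j\leq1\}.
\]
Then $\mu_{k+n}<\lambda_k$, and $n\geq1$ by \cite{F04}. Our task is to bound $n$ from below. In this section $A\lesssim B$ means $A\leq CB$ with $C$ depending only on $d$. Put $L:=-\Delta-1$,
\[
 q[u,v]:=\int_\Omega(\nabla u\cdot\nabla\overline v-u\overline v),\qquad
 \cH:=\{u\in H^1(\Omega):Lu=0\},
\]
and $q[u]:=q[u,u]$. The first lemma is the argument of \cite{F04}; see also \cite{FS10}.

\begin{lemma}\label{lem:index}
The form $q$ is non-negative on a closed subspace $\cH_+\subset\cH$ of codimension at most $n$.
\end{lemma}

\begin{proof}
In the $H^1$ inner product, $q|_{\cH}$ is represented by the identity minus a compact operator. Let $U$ be its negative spectral subspace; we show $\dim U\leq n$. Let $U_{\rm D}$ be spanned by the Dirichlet eigenfunctions with $\lambda_j\leq1$. For $u\in U$ and $\varphi\in U_{\rm D}$ we have $q[u+\varphi]=q[u]+q[\varphi]\leq0$, strictly if $u\neq0$. In particular, the sum $U+U_{\rm D}$ is direct.

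If $\dim U>n$, some $u+\varphi\neq0$ is $L^2$-orthogonal to all Neumann eigenfunctions with $\mu_j<1$. Then $q[u+\varphi]=0$, so $u=0$ and $\varphi\in H^1_0(\Omega)$ is a Neumann eigenfunction for the eigenvalue $1$. Its extension by zero solves $L\varphi=0$ in $\R^d$ and has compact support. Hence $\varphi=0$, a contradiction.
\end{proof}

Let $\chi$ be the indicator function of $\Omega$ and $\widehat\chi(\zeta)$ its unitary Fourier transform. We always write $a:=|\zeta|/2$. Define
\[
 \ell:=\frac{|\Omega|^{1/d}}{\sqrt{4\pi}},\qquad
 P_j:=\int\big(1-e^{-j^2da^2}\big)|\widehat\chi|^2\,d\zeta\quad(j\in\N),\qquad P:=P_1 .
\]
The number $P$ measures the perimeter of $\Omega$ at the scale of the wavelength.

\begin{lemma}\label{lem:P}
We have $\ell^2\geq\frac d{2e}k^{2/d}$, $P_j\leq jP$ and $P\geq\sqrt d\,|\Omega|/(12\ell)$. In particular,
\begin{align}\label{eq:Pk}
 P\gtrsim|\Omega|^{1-1/d}\gtrsim k^{1-1/d}.
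\end{align}
\end{lemma}

\begin{proof}
The Dirichlet heat kernel is bounded by the free heat kernel $K_t$. Thus $ke^{-t}\leq(\ell^2/t)^{d/2}$, and $t=d/2$ gives the first claim. By Plancherel's theorem,
\[
 P_j=\frac12\int K_{d/4}(x)\,\|\chi-\chi(\cdot+jx)\|_{L^1}\,dx,
\]
so the second claim is the triangle inequality. Finally, with $t=j^2d/4$,
\[
 P_j=|\Omega|-(K_t*\chi,\chi)\geq|\Omega|\big(1-(\ell^2/t)^{d/2}\big).
\]
For $j=\lceil3\ell/\sqrt d\rceil\leq6\ell/\sqrt d$ this is at least $|\Omega|/2$, and $P\geq P_j/j$.
\end{proof}

Let $\sigma$ be the uniform probability measure on the unit sphere, and let $e_\omega(x):=e^{i\omega\cdot x}$ for $|\omega|=1$. Then $e_\omega\in\cH$ and $q[e_\omega]=0$. Define $F_\omega\in H^{-1}(\R^d)$ by $(F_\omega,\varphi):=q[e_\omega,\varphi]$. It is supported on $\partial\Omega$, and
\begin{align}\label{eq:Fhat}
 \widehat{F_\omega}(\omega+\zeta)=(\zeta\cdot\omega)\,\widehat\chi(\zeta).
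\end{align}
For $0<\eta\leq1$ let $R_\eta:=(L-i\eta)^{-1}$ in $\R^d$. For $g\in L^2(\sigma)$ set
\[
 z_\omega:=R_\eta F_\omega,\qquad Eg:=\int g(\omega)e_\omega\,d\sigma,\qquad Zg:=\int g(\omega)z_\omega\,d\sigma .
\]
Under $\sigma$, each coordinate of $\omega$ has the density $p(s)=p(0)(1-s^2)^{(d-3)/2}$ on $(-1,1)$. Therefore \eqref{eq:Fhat} yields
\[
 \Sigma_\eta:=\int q[z_\omega,e_\omega]\,d\sigma=\int m_\eta(a)|\widehat\chi|^2\,d\zeta,\qquad
 m_\eta(a):=\int_{-1}^1\frac{4a^2s^2p(s)\,ds}{4a(a+s)-i\eta}.
\]
Put $\kappa(a):=1+|a-1|^{-1/2}$ if $d=2$ and $\kappa(a):=1$ if $d\geq4$, and let
\[
 \widetilde P:=\int\min\{a^2,1\}\,\kappa(a)\,|\widehat\chi|^2\,d\zeta .
\]
Note that $P\lesssim\widetilde P\lesssim|\Omega|^2\lesssim P^4$.

\begin{lemma}\label{lem:gain}
The limit $\Sigma:=\lim_{\eta\to0}\Sigma_\eta$ exists, and
\[
 |\Sigma_\eta-\Sigma|\lesssim\eta^{1/4}|\Omega|^2,\qquad|\Sigma|\gtrsim\widetilde P.
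\]
If $d\geq200$, then $|\Sigma|\geq P/(354d)$.
\end{lemma}

\begin{proof}
Let $G(z):=\int p(s)(z+s)^{-1}ds$ for $\Im z<0$, with boundary values taken from below. For $d=2$ we have $G(z)=(z^2-1)^{-1/2}$. For $d\geq4$ the density $p$ is H\"older continuous on $\R$, so $G$ is continuous up to the real axis. In that case an integration by parts, using $((1-s^2)p)'=-(d-1)sp$, gives
\begin{align}\label{eq:ODE}
 (1-z^2)G'+(d-3)zG=d-2 .
\end{align}
In both cases $H(z):=z^2G(z)-z$ satisfies $|H|\lesssim|z^2-1|^{-1/2}$ and $|H'|\lesssim|z^2-1|^{-1}+|z^2-1|^{-3/2}$. Since $m_\eta(a)=aH(a-\frac{i\eta}{4a})$, the function $m(a):=a^3G(a)-a^2$ obeys
\[
 |m_\eta-m|\lesssim\min\big\{\eta(1+|a-1|^{-3/2}),\,1+|a-1|^{-1/2}\big\}\lesssim\eta^{1/4}\big(1+|a-1|^{-3/4}\big).
\]
This proves the first estimate, with $\Sigma=\int m|\widehat\chi|^2$.

For $0<a<1$ we have $\Im m=\pi a^3p(a)$. Moreover $\Re G(a)\geq0$ there, by the explicit formula or by \eqref{eq:ODE} and $\Re G(0)=0$. Hence $\Re m\geq-a^2$. For $a>1$,
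\[
 m(a)=\int\frac{a^2s^2p(s)}{a^2-s^2}\,ds\geq\frac1d .
\]
If $d=2$, the explicit formula gives $m\gtrsim\kappa$ for $a>1$. If $d\geq4$, continuity gives $\Re m\geq\frac1{2d}$ on $[a_0,\infty)$ for some $a_0<1$. Consequently there are $c,C>0$, depending only on $d$, such that for each $j\geq2$ and a suitable $K=K(d,j)$,
\[
 \Re m+K\Im m\geq c\min\{a^2,1\}\kappa(a)-Ca^2\mathbf 1_{\{a<1/j\}} .
\]
Now $\int_{a<1/j}a^2|\widehat\chi|^2\lesssim j^{-2}P_j\leq P/j$. Fixing $j$ large, we get $|\Sigma|\gtrsim\widetilde P$.

For $d\geq200$ we make this explicit. The function $Y:=\Re G-a^{-1}-d^{-1}a^{-3}$ is odd on $0<|a|<1$, and $\Re m=\frac1d+a^3Y$. With $\nu:=(d-1)/2$, equation \eqref{eq:ODE} gives
\[
 \big((1-a^2)^{1-\nu}Y\big)'=\tfrac3d\,a^{-4}(1-a^2)^{-\nu}.
\]
Integrating the Laurent series term by term, we obtain for $0<a<1$
\[
 (1-a^2)^{1-\nu}Y\geq\tfrac3d\,a^{-3}\big(-\tfrac13-\nu a^2+\tfrac12\nu^2a^4\big).
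\]
Thus $\Re m\geq1/d$ whenever $a^2\geq5/(d-1)$.

For smaller $a$, use $p(0)\geq\sqrt{(d-3)/(2\pi)}$ and $p(a)\geq e^{-2.54}p(0)$. With $\tau:=a\sqrt d$ they give $d\Im m\geq\tau^3/11$. So for all $a$,
\[
 d\,(\Re m+176\Im m)\geq1-e^{-\tau^2}-2\tau^2\mathbf 1_{\{\tau<1/8\}}\geq1-e^{-\tau^2}-\tfrac1{16}\big(1-e^{-64\tau^2}\big).
\]
Integration yields $177d\,|\Sigma|\geq P-P_8/16\geq P/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first construct a function on which $q$ is very negative if $n$ is small. Up to and including Proposition~\ref{prop:trace}, both $d=2$ and $d\geq4$ are allowed. Fix a small $\varepsilon>0$ and set
\[
 h:=P^{-\varepsilon},\qquad\eta:=P^{-100}.
\]
From now on the constants in $\lesssim$ may depend on $d$ and $\varepsilon$. We write $A\lessapprox B$ if $A\lesssim P^{C\varepsilon}B$ with $C$ depending only on $d$. This absorbs fixed powers of $h^{-1}$ and $\log P$. Our bounds will have the form $n\gtrapprox P^\delta$ with $\delta<1$. Since $n\geq1$, we may assume that $P$ is large in terms of $d$ and $\varepsilon$, and that $n\leq P$. Then $|\Sigma_\eta|\gtrsim\widetilde P$ by Lemma~\ref{lem:gain}.

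Write $|u|_1^2:=|u|^2+|\nabla u|^2$ and $D(\xi):=\big||\xi|^2-1\big|+\eta$. For a weight $W\geq0$ let
\[
 \|u\|_W^2:=\int W|u|_1^2,\quad
 \|u\|_*^2:=\sup_{x\in\R^d,\,r\geq1}\frac1r\int_{B(x,r)}|u|_1^2,\quad
 \|y\|_X^2:=\int D\,|\widehat y|^2 .
\]
Thus $\|\cdot\|_\chi$ is the norm of $H^1(\Omega)$, and $\eta\|y\|_{L^2}^2\leq\|y\|_X^2$. The last norm is of Bourgain type; compare \cite{HT13}. Note that
\begin{align}\label{eq:RX}
 \|R_\eta F\|_X^2\leq2\int D^{-1}|\widehat F|^2=2\sup_{\|\varphi\|_X=1}|(F,\varphi)|^2 .
\end{align}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
 \item[(i)] There is a linear map $\Pi:\{u\in H^1(\Omega):Lu\in L^2(\Omega)\}\to\cH$ with $\|\Pi u-u\|_\chi\lesssim P^2\|Lu\|_{L^2(\Omega)}$.
 \item[(ii)] If $0\leq W\leq1$ and $u=Eg+y$ with $\|g\|\leq1$ and $\|y\|_X\leq1$, then $\|u\|_*\lessapprox1$ and $\|u\|_W\lessapprox(1+\|W\|_{L^1})^{1/(d+1)}$.
\end{enumerate}
\end{lemma}

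\begin{proof}
(i) The outgoing fundamental solution $\Psi$ of $L$ and its gradient lie in $L^1+L^\infty$. Put $\Pi u:=u-\Psi*(\chi Lu)$ and use $|\Omega|\lesssim P^2$.

(ii) We use the Stein--Tomas inequality $\|Eg\|_{L^{2(d+1)/(d-1)}}\lesssim\|g\|$ \cite[Chapter IX]{St93} and the Agmon--H\"ormander inequality $\int_{B(x,r)}|Eg|^2\lesssim r\|g\|^2$ \cite{AH76}. They apply to $\nabla Eg$ as well. With H\"older's inequality they give the claim for $Eg$.

Split $y=y'+y''$, where $\widehat{y'}$ is the part of $\widehat y$ in $\frac12\leq|\xi|\leq2$. Then $\|y''\|_{H^1}\lesssim1$. In polar coordinates, $y'(x)=\int_{1/2}^2(Eg_r)(rx)\,dr$, where $\int\|g_r\|\,dr\lesssim|\log\eta|^{1/2}$ by the Cauchy--Schwarz inequality. This reduces the claim for $y'$ to that for $Eg$.
\end{proof}

Let $\rho\geq0$ be a radial mollifier supported in the unit ball, and $\rho_r:=r^{-d}\rho(\cdot/r)$. Set
\[
 \theta:=\rho_h*\chi,\qquad b:=|\chi-\theta|+|\nabla\theta|.
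\]
The weight $b$ is supported within distance $h$ of $\partial\Omega$, and $b\lesssim h^{-1}$. For $|x|\leq1$, Plancherel's theorem gives $\|\chi-\chi(\cdot+x)\|_{L^1}\lesssim P$. Hence $\int b\lessapprox P$. For $u,\varphi\in H^1_{\rm loc}(\R^d)$ we have
\begin{align}\label{eq:split}
 q[u,\varphi]=\fb[u,\varphi]+(Lu,\theta\varphi),\qquad|\fb[u,\varphi]|\leq\|u\|_b\|\varphi\|_b,
\end{align}
where
\[
 \fb[u,\varphi]:=\int(\chi-\theta)(\nabla u\cdot\nabla\overline\varphi-u\overline\varphi)-\int\overline\varphi\,\nabla\theta\cdot\nabla u .
\]

\begin{lemma}\label{lem:HS}
Let $\Theta:=\widetilde P^{1/2}$ if $d=2$ and $\Theta:=P^{2/(d+1)}$ if $d\geq4$. Then
\[
 \int\|z_\omega\|_X^2\,d\sigma\lessapprox\widetilde P,\qquad
 \|Zg\|_X\lessapprox\Theta\|g\|,\qquad
 |\fb[y,y]|\lessapprox\Theta\|y\|_X^2 .
\]
\end{lemma}

\begin{proof}
We start from the two bounds
\begin{align}\label{eq:two}
 \int\frac{d\sigma(\omega)}{D(\omega+\zeta)}\lessapprox\frac{\kappa(a)}a\quad(a\leq2),\qquad
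 \int_{a\leq2}a\,\kappa(a)|\widehat\chi|^2\lessapprox\widetilde P .
\end{align}
The first follows from $\int_{|a+s|\leq t}p(s)\,ds\lesssim t\kappa(a)$ by summing over dyadic $t$. For the second, each range $\frac1{2j}\leq a\leq\frac1j$ with $j\geq2$ contributes $\lesssim P_j/j\leq P$, and the range $a\leq P^{-2}$ contributes $\lesssim1$.

The first assertion follows from \eqref{eq:Fhat}, \eqref{eq:RX} and \eqref{eq:two}, since $(\zeta\cdot\omega)^2\leq2D(\omega+\zeta)$ for $a\geq2$. For $d=2$ it implies the second. For $d\geq4$, note that $Zg=R_\eta F$ with $(F,\varphi)=\fb[Eg,\varphi]$. The second and third assertions then follow from \eqref{eq:RX}, \eqref{eq:split} and Lemma~\ref{lem:basic}\,(ii).

It remains to prove the third assertion for $d=2$. Split $y=y'+y''$ as in the previous proof. The terms containing $y''$ are $\lessapprox P^{1/3}\|y\|_X^2$. On the annulus $\mathcal A:=\{\frac12\leq|\xi|\leq2\}$, the Fourier kernel of $\fb$ between $\xi$ and $\xi+\zeta$ is $O(a|\widehat\chi(\zeta)|)$. The Cauchy--Schwarz inequality gives
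\[
 |\fb[y',y']|^2\lesssim\|y\|_X^4\int_{a\leq2}a^2|\widehat\chi|^2I(\zeta)\,d\zeta,\qquad
 I(\zeta):=\int_{\xi,\,\xi+\zeta\in\mathcal A}\frac{d\xi}{D(\xi)D(\xi+\zeta)} .
\]
By symmetry it suffices to integrate over $D(\xi)\leq D(\xi+\zeta)$. There, with $\xi=r\omega$, we have $D(\omega+\zeta)\lesssim D(\xi+\zeta)+|r-1|\lesssim D(\xi+\zeta)$. Hence $I(\zeta)\lessapprox\kappa(a)/a$, and \eqref{eq:two} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:trace}
There are $g$ with $\|g\|=1$ and $\beta\in\C$ with $|\beta|\leq1$ such that $y:=\beta Zg$ and $v:=Eg+y$ satisfy
\[
 \|y\|_X\leq1,\qquad Lv=i\eta y\ \text{ in }\Omega,\qquad-q[v]\gtrapprox\frac{\widetilde P}{n\Theta}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:split},
\[
 q[z_\omega]=\fb[z_\omega,z_\omega]+\fb[e_\omega,\theta z_\omega]+i\eta\int\theta|z_\omega|^2 .
\]
The middle term is $\lessapprox P^{1/2}P^{1/(d+1)}\|z_\omega\|_X$ in modulus. So Lemma~\ref{lem:HS} gives $\int|q[z_\omega]|\,d\sigma\lessapprox\Theta\widetilde P$. We can therefore choose $1\leq A\lessapprox\Theta$ with
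\[
 \int|q[z_\omega]|\,d\sigma\leq A|\Sigma_\eta|\qquad\text{and}\qquad\|Zg\|_X\leq A\|g\|\quad\text{for all }g.
\]
Let $\beta:=-\overline{\Sigma_\eta}/(A|\Sigma_\eta|)$ and $u_\omega:=e_\omega+\beta z_\omega$. As $q[e_\omega]=0$,
\begin{align}\label{eq:trace}
 \int q[u_\omega]\,d\sigma\leq-|\Sigma_\eta|/A .
\end{align}
Here $|\Sigma_\eta|/A\gtrapprox\widetilde P/\Theta\gtrsim P^{1/2}$, so $|\Sigma_\eta|/A\geq1$ for small $\varepsilon$ and large $P$.

In $\Omega$ we have $Lu_\omega=i\eta\beta z_\omega$. Lemmas~\ref{lem:basic} and \ref{lem:HS} give $\int\|u_\omega\|_\chi^2\,d\sigma\lessapprox P^6$ and $\int\|\Pi u_\omega-u_\omega\|_\chi^2\,d\sigma\lessapprox P^8\eta$. Thus replacing $u_\omega$ by $\Pi u_\omega$ changes the left-hand side of \eqref{eq:trace} by at most $P^{-2}$.

The resulting number is the trace of the self-adjoint trace class operator in $L^2(\sigma)$ with quadratic form $g\mapsto q[\Pi(Eg+\beta Zg)]$. By Lemma~\ref{lem:index} this operator has at most $n$ negative eigenvalues. A normalized eigenvector $g$ for the lowest one therefore satisfies $q[\Pi v]\leq-(|\Sigma_\eta|/A-P^{-2})/n$. Finally, $|q[\Pi v]-q[v]|\leq P^{-2}$ by Lemma~\ref{lem:basic}, and $n\leq P$. Hence $q[v]\leq-|\Sigma_\eta|/(2An)$.
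\end{proof}

For the rest of this section let $d=2$, and assume that
\begin{align}\label{eq:holes}
 \text{each connected component of $\R^2\setminus\Omega$ has diameter at least $1$.}
\end{align}
This holds if $\Omega$ is simply connected, since the complement is then connected and unbounded. The assumption enters only through the next lemma, by which a source near the boundary can be removed almost locally. Let $J:=\lceil101/\varepsilon\rceil$, so that $Ph^J\leq\eta$.

\begin{lemma}\label{lem:local}
Let $x_0\in\partial\Omega$ and $\varrho(x):=(1+|x-x_0|/h)^{-J}$. There is a linear map $T:L^2(\Omega)\to H^1(\Omega)$ such that
\[
 \int_\Omega\varrho^{-1}|Tf|_1^2+h^{-J}\int_\Omega|LTf-f|^2\lesssim\int_\Omega\varrho^{-1}|f|^2 .
\]
\end{lemma}

\begin{proof}
Take $x_0=0$. Let $r_0\leq\frac14$ be a constant, depending only on $J$, to be fixed below. Put $r_l:=2^{-l}r_0$ for $0\leq l\leq l_0$, where $h\leq r_{l_0}<2h$. The components of $\R^2\setminus\Omega$ are arcwise connected, because $\partial\Omega$ is Lipschitz. By \eqref{eq:holes} there are thus Jordan arcs in $\overline{B(0,r_l)}\setminus\Omega$ joining $0$ to $\partial B(0,r_l)$. Let $S_l$ be the corresponding operators from Lemma~\ref{lem:slit}.

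Let $f_l$ be the part of $f$ in $r_{l+1}\leq|x|<r_l$ for $l<l_0$, and the part in $|x|<r_{l_0}$ for $l=l_0$. Then $Sf:=\sum_l(S_lf_l)|_\Omega$ solves $-\Delta Sf=\mathbf 1_{B(0,r_0)}f$ in $\Omega$. We have $\varrho^{-1}\leq(r_l/h)^J(1+|x|/r_l)^J$ everywhere, and $(r_l/h)^J\leq2^J\varrho^{-1}$ on the support of $f_l$. Lemma~\ref{lem:slit} and $\sum r_l\leq2r_0$ therefore give
\[
 \int_\Omega\varrho^{-1}|Sf|_1^2\leq C_J\,r_0^2\int_\Omega\varrho^{-1}|f|^2 .
\]
Fix $r_0$ with $C_Jr_0^2\leq\frac14$. Then $f':=(1-S)^{-1}f$ exists in $L^2(\Omega,\varrho^{-1}dx)$ and has at most twice the norm of $f$. Put $Tf:=Sf'=f'-f$. Then $LTf-f=-\mathbf 1_{\{|x|\geq r_0\}}f'$, and $\varrho\lesssim h^J$ for $|x|\geq r_0$.
\end{proof}

Next we define an absorbing potential. Let $\{x_j\}$ be a maximal $h$-separated subset of $\partial\Omega$, and let $\varrho_j,T_j$ be given by Lemma~\ref{lem:local} at $x_j$. Put
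\[
 \gamma_j:=\int_{B(x_j,2h)}b,\qquad\gamma:=\sum_j\gamma_j\varrho_j .
\]
Then $0<\gamma\lesssim1$ and $\int\gamma\lesssim\sum\gamma_j\lessapprox P$. Moreover,
\begin{align}\label{eq:gamma}
 \int_{B(x,h)}(b+\gamma)\lesssim\inf_{B(x,2h)}\gamma\qquad\text{for all }x\in\R^2.
\end{align}
The next estimate uses a Morawetz multiplier, in the manner of Perthame and Vega \cite{PV99}.

\begin{lemma}\label{lem:absorb}
For $f\in L^2(\R^2)$ let $w\in H^2(\R^2)$ be the solution of $Lw=f+i(\gamma+\eta)w$. Then
\[
 \cN(w)^2:=\|w\|_*^2+\|w\|_{b+\gamma+\eta}^2\lessapprox\int|f|\,|w|_1+\|f\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
The solution exists and is unique, since $L$ is self-adjoint and $\gamma+\eta$ is bounded and at least $\eta$. Denote the right-hand side of the claim by $\mathcal R$. Testing the equation with $w$ and taking imaginary parts gives $\int(\gamma+\eta)|w|^2\leq\mathcal R$. Hence $\|Lw\|_{L^2}^2\lesssim\mathcal R$ and $\eta\|w\|_{H^1}^2\lesssim\mathcal R$.

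On a disk $B=B(x,2h)$ write $w=w'+w''$, with $w''\in H^1_0(B)$ and $Lw'=0$. Then $\|w''\|_{H^1}\lesssim\|Lw\|_{L^2(B)}$, and $|w'|_1\lesssim h^{-2}\|w'\|_{L^2(B)}$ on $B(x,h)$. We use \eqref{eq:gamma} and sum over a covering of bounded overlap. This gives $\|w\|_{b+\gamma}^2\lessapprox\int\gamma|w|^2+\|Lw\|_{L^2}^2\lesssim\mathcal R$. In particular, $\int|Lw|\,|w|_1\lessapprox\mathcal R$.

Now let $\psi:=(r^2+|x-x_0|^2)^{1/2}$ with $r\geq1$, and $\psi_1:=r^2\psi^{-3}$. Integration by parts gives
\begin{align*}
 \Re\int Lw\,(2\nabla\psi\cdot\nabla\overline w+\overline w\Delta\psi)&=2\int\nabla^2\psi(\nabla w,\nabla\overline w)-\frac12\int|w|^2\Delta^2\psi,\\
 \Re\int Lw\,\psi_1\overline w&=\int\psi_1(|\nabla w|^2-|w|^2)-\frac12\int|w|^2\Delta\psi_1 .
\end{align*}
Here $\nabla^2\psi\geq\psi_1$ as a matrix and $|\Delta^2\psi|+|\Delta\psi_1|\lesssim\psi^{-3}$, while $\nabla\psi$, $\Delta\psi$ and $\psi_1$ are uniformly bounded. Therefore
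\[
 \frac1r\int_{B(x_0,r)}|w|_1^2\lesssim\int|Lw|\,|w|_1+\int\psi^{-3}|w|^2 .
\]
Let $A<\infty$ be the supremum of the left-hand side over $x_0$ and $r\geq r_1$. For $r\geq r_1$ the last integral is $\lesssim r_1^{-2}A$, so it can be absorbed if $r_1$ is a large constant. Thus $\|w\|_*^2\leq r_1A\lessapprox\mathcal R$.
\end{proof}

We come to the central step, which says that $q[v]$ can be very negative only if $n$ is large. Meeting orthogonality conditions by a topological argument is a classical device; see, for example, \cite{H70}.

\begin{proposition}\label{prop:vortex}
If $d=2$ and \eqref{eq:holes} holds, then the function $v$ from Proposition~\ref{prop:trace} satisfies
\[
 -q[v]\lessapprox nP^{1/3}+n^2 .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}\,(ii),
\begin{align}\label{eq:v}
 \|v\|_*\lessapprox1,\qquad\|v\|_{b+\gamma}\lessapprox P^{1/3},\qquad\|v\|_{\chi+\theta}\lessapprox P .
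\end{align}

{\bf Step 1.} We insert vortices into $v$. Identify $\R^2$ with $\C$. For a complex polynomial $Q\neq0$ of degree at most $n$, with zeros $a_j$, set
\[
 \phi=\phi_Q:=Q\exp(-\rho_n*\log|Q|).
\]
Up to a constant of modulus one, $\phi(x)=\prod_j\vartheta((x-a_j)/n)$, where $\vartheta(x):=x\exp(-(\rho*\log|\cdot|)(x))$. The function $\vartheta$ is smooth, satisfies $|\vartheta|\leq1$, and equals $x/|x|$ for $|x|\geq1$. Hence $|\phi|\leq1$, with equality outside the disks $B(a_j,n)$, and
\[
 |\nabla\phi|+|\Delta\phi|\lesssim\delta,\qquad\delta(x):=\sum_j\frac1{n+|x-a_j|}\leq1 .
\]
Decompose the region $|x-a_j|\leq\eta^{-1}$ dyadically and use \eqref{eq:v}. For any $u\in H^1_{\rm loc}(\R^2)$ this gives
\begin{align}\label{eq:delta}
 \int_\Omega\delta\,|v|_1|u|_1\lessapprox n\|u\|_*+n\eta P\|u\|_\chi .
\end{align}
In particular, $\int_\Omega\delta|v|_1^2\lessapprox n$. It follows that
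\begin{align}\label{eq:step1}
 |q[\phi v]-q[v]|\lesssim\sum_j\int_{B(a_j,n)}|v|_1^2+\int_\Omega\delta|v|_1^2\lessapprox n^2 .
\end{align}

{\bf Step 2.} We correct $\phi v$ to an element of $\cH$. Let $f:=L(\phi v)$ in $\Omega$ and $f:=0$ elsewhere. Then $|f|\lesssim\chi(\delta|v|_1+\eta|y|)$ with $\|y\|_{L^2}\leq\eta^{-1/2}$. Let $w$ be as in Lemma~\ref{lem:absorb}. Since $\|w\|_{H^1}\leq\eta^{-1/2}\cN(w)$, \eqref{eq:delta} yields
\[
 \|f\|_{L^2}^2+\int|f|\,|v|\lessapprox n,\qquad\int|f|\,|w|_1\lessapprox n\,\cN(w).
\]
Lemma~\ref{lem:absorb} now gives $\cN(w)\lessapprox n$.

Put $u_0:=\phi v-w$. Then $q[u_0]-q[\phi v]=-\Re q[w,2\phi v-w]$. We apply \eqref{eq:split} with $Lw=f+i(\gamma+\eta)w$, and use \eqref{eq:v} and the bounds just obtained. The result is
\begin{align}\label{eq:step2}
 |q[u_0]-q[\phi v]|\lessapprox nP^{1/3}+n^2 .
\end{align}

In $\Omega$ we have $Lu_0=-i(\gamma+\eta)w$. To remove the first part of this source, let
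\[
 w_1:=\sum_j\gamma_jT_j(i\varrho_jw),\qquad u:=u_0+w_1\quad\text{in }\Omega .
\]
By the Cauchy--Schwarz inequality, $|w_1|_1^2\leq\gamma\sum_j\gamma_j\varrho_j^{-1}|T_j(i\varrho_jw)|_1^2$. So Lemma~\ref{lem:local} gives
\begin{gather*}
 \int_\Omega\gamma^{-1}|w_1|_1^2\lesssim\int\gamma|w|^2\lessapprox n^2,\\
 \|Lw_1-i\gamma w\|_{L^2(\Omega)}^2\lesssim h^J\Big(\sum_j\gamma_j\Big)\int\gamma|w|^2\lessapprox\eta n^2 .
\end{gather*}
As $\|u_0\|_\gamma\lessapprox P^{1/3}+n$ and $\gamma\lesssim1$, we conclude that
\begin{align}\label{eq:step3}
 |q[u]-q[u_0]|\lessapprox nP^{1/3}+n^2,\qquad\|Lu\|_{L^2(\Omega)}\lessapprox n\eta^{1/2}.
\end{align}

Finally we apply $\Pi$. We have $w=R_\eta(f+i\gamma w)$, and the $L^1$ and $L^2$ norms of $f+i\gamma w$ are $\lessapprox nP$. By \eqref{eq:RX}, $\|w\|_X\lessapprox nP\leq P^2$. Lemma~\ref{lem:basic} then gives $\|u\|_\chi\lessapprox P^3$ and $\|\Pi u-u\|_\chi\lessapprox P^3\eta^{1/2}$. Together with \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, this shows that $u_Q:=\Pi u\in\cH$ satisfies
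\begin{align}\label{eq:uQ}
 |q[u_Q]-q[v]|\lessapprox nP^{1/3}+n^2
\end{align}
uniformly in $Q$.

{\bf Step 3.} We choose $Q$. The function $\log|Q|$ depends continuously on $Q\neq0$ in $L^1_{\rm loc}$. So $Q\mapsto\phi_Q$ is continuous into $C^2(\overline\Omega)$, and it is odd. The construction in Step~2 is a bounded linear map from $C^2(\overline\Omega)$ to $\cH$. Thus $Q\mapsto u_Q$ induces an odd continuous map from the unit sphere $S^{2n+1}$ of coefficient vectors to $\cH/\cH_+$. By Lemma~\ref{lem:index}, this quotient has real dimension at most $2n$. The Borsuk--Ulam theorem provides a $Q$ with $u_Q\in\cH_+$. Then $q[u_Q]\geq0$, and \eqref{eq:uQ} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions~\ref{prop:trace} and \ref{prop:vortex} give
\[
 P^{1/2}\lesssim\widetilde P^{1/2}\lessapprox n^2P^{1/3}+n^3,
\]
so $n\gtrapprox P^{1/12}$. Given $\alpha<\frac1{24}$, take $\varepsilon$ small and use \eqref{eq:Pk}. We obtain
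\begin{align}\label{eq:n}
 n\geq c_1k^\alpha
\end{align}
with $c_1>0$ depending only on $\alpha$. Let $c:=c_1/3$. If $ck^\alpha\geq1$, then $n\geq2+\lfloor ck^\alpha\rfloor$, and \eqref{eq:main} follows from $\mu_{k+n}<\lambda_k$. If $ck^\alpha<1$, then \eqref{eq:main} reads $\mu_{k+2}<\lambda_k$, which is \cite[Theorem 1.1]{R26}.
\end{proof}

\begin{remark}
The bound \eqref{eq:n} used only \eqref{eq:holes}. Undoing the scaling, we find that $\mu_{k+\lceil c_1k^\alpha\rceil}<\lambda_k$ on any bounded planar Lipschitz domain whose holes all have diameter at least $\lambda_k^{-1/2}$, however many holes there are. On a fixed domain this covers all large $k$. We have no uniform bound of this kind when smaller holes are present.
\end{remark}

\section{Proof of Theorem \ref{thm:higher}}

In dimensions $d\geq4$ the trace argument alone suffices.

\begin{proof}[Proof of Theorem \ref{thm:higher}\,(i)]
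Let $v$ be as in Proposition~\ref{prop:trace}. By \eqref{eq:split},
\[
 q[v]=\fb[v,v]+\beta\,\fb[Eg,\theta v]+i\eta\int\theta y\overline v .
\]
Lemma~\ref{lem:basic}\,(ii) gives $|q[v]|\lessapprox\Theta$. Hence $n\gtrapprox P/\Theta^2=P^{(d-3)/(d+1)}$. Now take $\varepsilon$ small and apply \eqref{eq:Pk}.
\end{proof}

For part (ii) we need explicit constants. We obtain them from the dispersive estimate for the free propagator, as in \cite{K66}. Let $\cD u:=(u,\nabla u)$ and $c_d:=(2\pi)^{-d}|B(0,1)|$.

\begin{lemma}\label{lem:kato}
Let $d\geq200$ and $M:=5\ell^2$. As $\eta\to0$, the operators $\chi\cD R_\eta\cD^*\chi$ in $L^2(\Omega)^{d+1}$ converge in norm to an operator of norm at most $M$. Moreover, $\|Eg\|_\chi^2\leq M(dc_d)^{-1}\|g\|^2$.
\end{lemma}

\begin{proof}
With $z:=1+i\eta$ we have
\[
 R_\eta=\int_0^1e^{t(z+\Delta)}\,dt+i\int_0^\infty e^{(1+it)(z+\Delta)}\,dt .
\]
Between $\cD$ and $\cD^*$, the first term is a Fourier multiplier of norm at most $2e$, and it depends continuously on $\eta\geq0$ in norm.

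Let $\tau:=1+it$. The operator $\cD e^{\tau\Delta}\cD^*$ has norm $\sup_{s\geq0}(1+s)e^{-s}=1$. With $s:=|x|^2/(4|\tau|^2)$, its convolution kernel has matrix norm at most
\[
 (4\pi|\tau|)^{-d/2}\big(\tfrac32+s\big)e^{-s}\leq\tfrac32(4\pi t)^{-d/2}.
\]
Its compression to $\Omega$ thus has norm at most $\frac32\min\{1,(\ell^2/t)^{d/2}\}$. Since $|e^{\tau z}|\leq e$, dominated convergence gives the limit. Its norm is at most $2e+\frac{3e}2\frac d{d-2}\ell^2$. This is at most $M$, because $\ell^2\geq36$ by Lemma~\ref{lem:P}.

The imaginary part of the limit is $\frac\pi2dc_d\,(\chi\cD E)(\chi\cD E)^*$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}\,(ii)]
We have $F_\omega=\cD^*\chi(-e_\omega,\nabla e_\omega)$. By Lemma~\ref{lem:kato}, $z_\omega$ converges in $H^1(\Omega)$ as $\eta\to0$, uniformly in $\omega$. We now write $z_\omega$ and $Z$ for the limits. Then $z_\omega\in\cH$, $\int q[z_\omega,e_\omega]\,d\sigma=\Sigma$, and
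\[
 \|z_\omega\|_\chi^2\leq2M^2|\Omega|,\qquad\|Zg\|_\chi\leq M\|Eg\|_\chi,\qquad|\Sigma|\leq2M|\Omega| .
\]
Let $\beta:=-\overline\Sigma/(2M^2|\Omega|)$, so that $|\beta|M\leq1$. Consider the operator in $L^2(\sigma)$ with quadratic form $g\mapsto q[Eg+\beta Zg]$. Its trace is at most $-|\Sigma|^2/(2M^2|\Omega|)$, its norm is at most $4M/(dc_d)$, and it has at most $n$ negative eigenvalues.

Lemmas~\ref{lem:P} and \ref{lem:gain} give $|\Sigma|\geq|\Omega|/(4248\sqrt d\,\ell)$. With $V:=c_d|\Omega|=\ell^d/\Gamma(\frac d2+1)$, we get
\[
 n\geq\frac{dc_d|\Sigma|^2}{8M^3|\Omega|}\geq\frac V{2\cdot10^{10}\,\ell^8}.
\]
Stirling's formula gives $\Gamma(\frac d2+1)^2\leq4d\,(\frac d{2e})^d$, and hence $\ell^2\leq\frac d5V^{2/d}$.

The first Dirichlet eigenvalue of the unit ball is at least $d^2/4$, as one sees from $d\int u^2=-2\int u\,x\cdot\nabla u$. Since $\lambda_1\leq1$, the Faber--Krahn inequality yields $|\Omega|\geq|B(0,1)|(d/2)^d$. Therefore $V\geq(e/2)^d/(4d)$, and
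\[
 n\geq10^{-8}d^{-4}V^{1-8/d}\geq10^{-10}d^{-5}(e/2)^d .
\]
The right-hand side exceeds $10^5$ at $d=200$, and its ratio to $d$ increases from there on.
\end{proof}

\begin{remark}
The proof of (ii) uses the Lipschitz condition only through the compactness of the embedding $H^1(\Omega)\subset L^2(\Omega)$, which is the setting of \cite{F26a}. Together with $n\geq1$ for $d<200$, it proves \cite[Conjecture 1.5]{F26a} in that generality. The exponent in (i) vanishes at $d=3$, and we make no claim in that dimension.
\end{remark}

\appendix

\section{The Poisson equation in a slit plane}

The proof of Lemma~\ref{lem:local} needs rapidly decaying solutions outside an arc, with bounds that do not depend on its shape.

\begin{lemma}\label{lem:slit}
Let $J\geq3$ be an integer, $0<r\leq1$, and let $K\subset\overline{B(0,r)}\subset\R^2$ be a Jordan arc joining $0$ to $\partial B(0,r)$. There is a linear map $S$, defined on the functions $f\in L^2(\R^2)$ supported in $\overline{B(0,r)}$, such that $-\Delta Sf=f$ in $\R^2\setminus K$ and
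\[
 \int_{\R^2\setminus K}(1+|x|/r)^J\,|Sf|_1^2\leq C_J\,r^2\|f\|_{L^2}^2,
\]
where $C_J$ depends only on $J$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$ and $\|f\|_{L^2}=1$. Let $\Phi$ map $(\C\cup\{\infty\})\setminus K$ conformally onto the unit disk, with $\Phi(z)=c/z+O(z^{-2})$ and $c>0$. Then $c$ is the logarithmic capacity of $K$, so $\frac14\leq c\leq1$.

Apply Koebe's distortion theorem to $\Phi(1/z)/c$. It shows that $\log(z\Phi(z))$ is holomorphic for $|z|>1$ and bounded by an absolute constant for $|z|\geq\frac32$. Since $|\Phi|\to1$ at $K$, the minimum principle bounds $|\Phi|$ below by an absolute constant on $B(0,2)\setminus K$. Also $\int|\Phi'|^2=\pi$. So $\log|\Phi|$ and $\Phi^j$, $0\leq j\leq J$, have norm at most $C_J$ in $H^1(B(0,2)\setminus K)$.

The logarithmic potential $u:=-\frac1{2\pi}\log|\cdot|*f$ is bounded in $H^1(B(0,2))$ by an absolute constant. Let $c_0:=-\frac1{2\pi}\int f$. For $|z|\geq\frac32$, the function $u+c_0\log|\Phi|$ is the sum of a power series in $1/z$ and one in $1/\overline z$, both bounded by an absolute constant.

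There are polynomials $A_1,A_2$ of degree at most $J$ such that $A_1(\Phi)$ and $A_2(\overline\Phi)$ agree with these two series up to order $J$. Their coefficients solve triangular systems with diagonal entries $c^j$. Hence they depend linearly on $f$ and are bounded by $C_J$. Put
\[
 Sf:=u+c_0\log|\Phi|-A_1(\Phi)-A_2(\overline\Phi).
\]
Then $-\Delta Sf=f$ outside $K$, the norm of $Sf$ in $H^1(B(0,2)\setminus K)$ is at most $C_J$, and $|Sf|_1\leq C_J|z|^{-J-1}$ for $|z|\geq2$. The estimate follows.
\end{proof}

\subsection*{AI disclosure}
The arguments and the text of this note were produced by an AI system.

\end{document}
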